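\documentclass[draftclsnofoot,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\KL}{\mathrm{KL}}

\begin{document}
\title{Partitions of Random Induced Subgraphs with Applications to Sample-Optimal Testing of Partition Properties and Independent Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A partition property of order $K$ asks whether the vertices of a graph can be split into $K$ parts with admissible sizes and edge densities. Goldreich, Goldwasser and Ron showed that such a property can be tested on a random vertex sample of size independent of the graph, and Shapira and Stagni reduced this size to a polynomial in $K/\eps$. This paper identifies the polynomial. First, it proves that the sets of size and density profiles attainable in a graph and in a random sample of $k$ vertices are within expected Hausdorff distance $O(\sqrt{K/k}\log k)$ in the $\ell_1$ norm. The result extends to hypergraphs and to partitions of a small fraction of the vertices. Its proof resembles in outline the method used to show that random block subdictionaries are well conditioned. Second, it shows that $K/\eps^2$ vertices are necessary and sufficient, up to logarithmic factors, for testing partition properties of order $K$, and that the same number suffices for estimating the distance to them. Third, it shows that the distance to having an independent set of size $\rho n$ can be estimated within $\eps$ from $\widetilde O(\rho^3/\eps^2)$ vertices in graphs and from $\widetilde O(\rho^{2r-1}/\eps^2)$ vertices in $r$-uniform hypergraphs. For fixed $r$ this is optimal up to logarithmic factors, even for testing.
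\end{abstract}

\begin{IEEEkeywords}
Decoupling, distance estimation, independent sets, partition properties, property testing, random block submatrices, sample complexity
\end{IEEEkeywords}

\section{Introduction}
Consider an $r$-uniform hypergraph $G$ on $n$ vertices that is too large to read; graphs are the case $r=2$. Its distance $\dist(G,\Pi)$ to a property $\Pi$ is the least number of edge insertions and deletions that give $G$ the property, divided by $n^r$. An \emph{$\eps$-tester} distinguishes $G\in\Pi$ from $\dist(G,\Pi)\ge\eps$. An \emph{$\eps$-estimator} approximates $\dist(G,\Pi)$ within $\eps$. Both query whether $r$-sets are edges, and both must succeed with probability at least $2/3$. Their \emph{sample complexity} is the number of distinct vertices that appear in their queries. The basic question is how many vertices are needed.

The founding paper of the subject \cite{GGR} studied this question for \emph{partition properties}. These ask for a partition into $K$ parts whose sizes and edge densities lie in given ranges, and they include colorability, large cuts, small bisections and large cliques. The bound in \cite{GGR} is exponential in $K$. It was extended to hypergraphs in \cite{FMS}, and distance estimation for a subclass was studied in \cite{FR}. Shapira and Stagni \cite{SS} obtained a tester of complexity $\mathrm{poly}(K/\eps)$ and showed that neither dependence can be subpolynomial. Testers can in turn be converted into estimators with a polynomial loss \cite{CS}. To our knowledge, the correct polynomial was not known for either task.

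More is known in two special cases. For Max-Cut and dense constraint satisfaction, the best bounds were long of order $\eps^{-4}$ \cite{AFKK,RV,MS}. The optimal order $\eps^{-2}$ was recently reached by Bender and Krauthgamer \cite{BK} for Max-Cut and by Bei and Wu \cite{BW} for fixed arity and alphabet size; see \cite{BCCFM} for large arity. Such problems optimize one linear function of the densities, whereas a partition property may constrain all densities and sizes at once. For independent sets of size $\rho n$ in graphs, Blais and Seth \cite{BS} gave a tester with $\widetilde O(\rho^3/\eps^2)$ samples, which matches a lower bound from \cite{FLS}. Seth \cite{Seth} showed that this many samples also separate distance $\eps/\mathrm{polylog}(1/\eps)$ from distance $\eps$. That result does not cover distances within a constant factor of each other. Testers for hypergraphs are given in \cite{Lan,GNS}.

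Our approach has a parallel in sparse approximation. Bajwa, Duarte and Calderbank \cite{BDC}, building on \cite{Rud,RV,Tropp}, prove that most block subdictionaries of an incoherent dictionary are well conditioned. They control every quadratic form of a random principal block submatrix at once, in four steps: decouple the rows from the columns, symmetrize, apply a Khintchine inequality, and solve a self-bounding inequality $E^2\le bE+c$. A vertex sample also selects a random principal block submatrix, with one block per vertex and one column per part. The obstacle to using the same steps is that decoupling loses a constant factor, while we need a small additive error.

\subsection{Our Contributions}
Our first contribution is an argument of similar outline with no multiplicative loss. It gives Theorem~\ref{thm:main}, which compares all partitions of a hypergraph with all partitions of a random sample.

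Our second contribution determines the worst-case sample complexity of partition properties of order $K$ up to logarithmic factors. We give an estimator with $O(K\eps^{-2}\log^2(K/\eps))$ samples (Theorem~\ref{thm:upper}) and a property whose testers need $\Omega(K\eps^{-2}/\log^3K)$ samples (Theorem~\ref{thm:lower}).

Our third contribution is an estimator for the distance to having a large independent set (Theorem~\ref{thm:ind}). For graphs it uses no more samples than the tester of \cite{BS}, up to a constant factor, and it removes the polylogarithmic gap required in \cite{Seth}. For hypergraphs it has the optimal powers of $\rho$ and $\eps$.

\subsection{Notational Convention and Organization}
We write $[K]=\{1,\dots,K\}$, $x_+=\max(x,0)$ and $\mu(g)=\sum_x\mu(x)g(x)$. Inequalities between measures are pointwise. The letters $C,c$ denote positive absolute constants that may change between occurrences, and $\widetilde O$ hides logarithmic factors. Mutual information and relative entropy, in natural logarithms, are denoted by $\I$ and $\KL$.

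Section~\ref{sec:main} contains the sampling theorem. Sections~\ref{sec:part} and~\ref{sec:ind} apply it to partition properties and independent sets, and Section~\ref{sec:conc} concludes. The lemmas and the applications are proved in the appendices.

\section{Partitions of Random Induced Subgraphs}\label{sec:main}
Fix a finite set $V$, integers $r\ge2$ and $K\ge1$, a number $\rho\in(0,1]$, and a symmetric function $A:V^r\to[0,1]$. For a hypergraph, $A$ is the indicator of the ordered tuples that form an edge. We study the ways of choosing a $\rho$ fraction of the vertices and splitting it into $K$ parts, allowing vertices to be divided fractionally.

\subsection{Main Result}
\begin{defi}[Profiles]
For a probability measure $\mu$ on $V$, let $\cN(\mu)$ be the set of probability measures $\nu$ on $V\times[K]$ whose marginal on $V$ is at most $\mu/\rho$. The \emph{profile} of $\nu$ is $P(\nu)=(s,d)$, where
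\[
s_a=\sum_{x\in V}\nu(x,a),\qquad
d_{a_1\dots a_r}=\sum_{x\in V^r}A(x)\prod_{i=1}^r\nu(x_i,a_i).
\]
Set $\cQ(\mu)=P(\cN(\mu))$. Distances between profiles, including the Hausdorff distance $d_{\mathrm H}$, are measured in the norm $\|(s,d)\|=r\|s\|_1+\|d\|_1$.
\end{defi}

For $r=2$ and $\rho=1$, the set $\cQ(\mu)$ is the set of fractional $K$-quotients of \cite{BCLSV}. It is compact but need not be convex. Let $\mu_k$ be the empirical measure of $k$ independent draws from $\mu$. The set $\cQ(\mu_k)$ depends on $A$ only through its values on the sampled vertices.

\begin{thm}\label{thm:main}
For every $A$, every $\mu$ and every $k\ge2$,
\[
\E\,d_{\mathrm H}\big(\cQ(\mu),\cQ(\mu_k)\big)\le C\sqrt{\frac{r^3K\log(3/\rho)}{\rho k}}\;\log k .
\]
If $\rho=1$, the left side is also at most $CK\sqrt{r^3/k}$.
\end{thm}

Thus a polylogarithmic number of sampled vertices per part suffices for fixed $r$ and fixed accuracy, although a profile has about $K^r$ coordinates. The bound covers partitions chosen after the sample has been seen.

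\subsection{Proof of Theorem~\ref{thm:main}}
For $g:V\to\mathbb R$, let $S_\mu(g)$ be the average of $g$ over its top $\rho$ fraction under $\mu$:
\begin{equation}\label{eq:S}
S_\mu(g)=\max\{\omega(g):\omega\text{ a probability measure},\ \omega\le\mu/\rho\}
=\min_{\lambda\in\mathbb R}\Big\{\lambda+\frac{\mu((g-\lambda)_+)}{\rho}\Big\}.
\end{equation}
The second equality is linear programming duality \cite{RU}. The minimum is attained at a quantile $\lambda\in[\min g,\max g]$ with $\mu\{g>\lambda\}\le\rho$.

For a measure $M$ on $V$, let $\cG(M)$ consist of the functions $g=\max_{a\in[K]}h_a$ with
\begin{equation}\label{eq:h}
h_a(x)=c_a+\sum_{z\in V^{r-1}}\theta_a(z)A(x,z)\,\omega^{\otimes(r-1)}(z),
\end{equation}
where $|c_a|\le1$, $|\theta_a(z)|\le1$, and $\omega\le M/\rho$ is a probability measure. These functions take values in $[-2,2]$. The class contains $0$ and grows with $M$.

The first lemma is the decoupling step. It reduces a problem in which the sample occupies all $r$ arguments of $A$ to one in which it is compared with $\mu$ in a single argument.

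\begin{lem}\label{lem:dec}
For any probability measures $\mu,\mu'$ on $V$,
\[
d_{\mathrm H}\big(\cQ(\mu),\cQ(\mu')\big)\le r\sup_{g\in\cG(\mu+\mu')}|S_\mu(g)-S_{\mu'}(g)| .
\]
\end{lem}

The second lemma plays the role of the Khintchine inequality.

\begin{lem}\label{lem:kh}
Fix $k\ge2$, points $z_j^+,z_j^-\in V$ for $j\in[k]$, and a measure $M$ of total mass $3$. Let $\xi$ be uniform on $\{\pm1\}^k$, let $\mu_\xi$ be the empirical measure of the points $z_j^{\xi_j}$, and put $\kappa=r\log(3/\rho)$. Then
\[
\E\sup_{g\in\cG(M)}\big(S_{\mu_{-\xi}}(g)-S_{\mu_\xi}(g)\big)\le C\sqrt{\frac{K\kappa}{\rho k}}\;\log k .
\]
If $\rho=1$, the left side is also at most $CK\sqrt{\kappa/k}$.
\end{lem}

The lemmas are proved in Appendices~\ref{app:dec} and~\ref{app:kh}.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Let $\mu_k'$ be an independent copy of $\mu_k$. We first check that, for each fixed $g$ with $|g|\le2$,
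\begin{equation}\label{eq:bias}
0\le S_\mu(g)-\E S_{\mu_k'}(g)\le 2/\sqrt{\rho k}.
\end{equation}
The left inequality follows by using in \eqref{eq:S} the value of $\lambda$ that is optimal for $\mu$. For the right one, write the maximizer for $\mu$ as $f\mu/\rho$, with $0\le f\le1$ and $\mu(f)=\rho$. The integral of $g$ against $f\mu_k'/\rho$ has mean $S_\mu(g)$. Adding or removing mass $|\mu_k'(f)/\rho-1|$ turns this measure into a probability measure below $\mu_k'/\rho$. That mass has mean at most $1/\sqrt{\rho k}$, which proves \eqref{eq:bias}.

The class $\cG(\mu+\mu_k)$ does not depend on $\mu_k'$, and it is contained in $\cG(M)$ for $M=\mu+\mu_k+\mu_k'$. Lemma~\ref{lem:dec}, \eqref{eq:bias} and Jensen's inequality give
\[
\frac1r\,\E\,d_{\mathrm H}\le\frac{2}{\sqrt{\rho k}}+\E\sup_{g\in\cG(M)}|S_{\mu_k'}(g)-S_{\mu_k}(g)|
\le\frac{2}{\sqrt{\rho k}}+2\,\E\sup_{g\in\cG(M)}\big(S_{\mu_k'}(g)-S_{\mu_k}(g)\big).
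\]
The last step holds because the two one-sided suprema are nonnegative and have the same law.

Now draw $2k$ independent points $z_j^\pm$ from $\mu$, and realize the two samples as $\mu_k=\mu_\xi$ and $\mu_k'=\mu_{-\xi}$. The measure $M$ does not depend on $\xi$. Applying Lemma~\ref{lem:kh} conditionally on the points proves both bounds.
\end{IEEEproof}

\subsection{Discussion}
For graphs, $d_{ab}$ is the quadratic form of $A\otimes e_ae_b^{\mathsf T}$ at $\nu$, so Theorem~\ref{thm:main} concerns the joint range of $K^2$ quadratic forms on a random principal block submatrix. Our proof resembles that of \cite{BDC} in outline. Their decoupling lemma splits the indices once and pays a factor of $2$. Lemma~\ref{lem:dec} instead exchanges one measure for the other in many small portions, so that the interaction of each portion with itself is negligible. Gradual replacement of this kind goes back to \cite{GGR,MS}. The self-bounding step appears in \eqref{eq:self}, and it is the reason that the bound has $\sqrt\rho$ rather than $\rho$ in the denominator.

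The proof of Lemma~\ref{lem:kh} combines Maurey's empirical method \cite{Pis} with chaining by mutual information \cite{AAV,ZTL} on a double sample \cite{SZ}. That a maximum of $K$ functions costs about $\sqrt K$ is known in learning theory \cite{FoR}. We resample each approximation from a posterior distribution, which makes the information costs of the scales telescope, much as in correlation rounding \cite{RT}. The second bound in Theorem~\ref{thm:main} includes the rate $k^{-1/2}$ for constraint satisfaction over a fixed alphabet; that special case is due to \cite{BW,BK}.

\section{Application: Partition Properties}\label{sec:part}
\subsection{Problem Formulation}
In this section $\rho=1$, $K\ge2$, and $\mu$ is uniform on the $n$ vertices of $G$. A partition $\sigma:V\to[K]$ defines the uniform measure $\nu_\sigma$ on the pairs $(x,\sigma(x))$. Its profile records the size of each part and the number of edges of each type.

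A \emph{partition property of order $K$} is specified by sets $\cP_n$ of profiles of partitioned $n$-vertex hypergraphs. A hypergraph has the property if $P(\nu_\sigma)\in\cP_n$ for some $\sigma$. We consider those $n$ for which $\cP_n$ is nonempty. Interval constraints on sizes and densities, as in \cite{GGR,SS}, are a special case; our sets $\cP_n$ are arbitrary.

\subsection{Main Results and Discussion}
The following theorem is proved in Appendix~\ref{app:upper}.

\begin{thm}\label{thm:upper}
Let $0<\eps\le1/2$. Every partition property of order $K$ of $r$-uniform hypergraphs has a nonadaptive $\eps$-estimator with sample complexity at most
\[
k=\Big\lceil \frac{CK}{\eps^2}\min\{K,\log^2(K/\eps)\}\Big\rceil
\]
that makes at most $C(k\log K+K^r)/\eps^2$ queries.
\end{thm}

An $(\eps/3)$-estimator is in particular an $\eps$-tester. The next theorem, proved in Appendix~\ref{app:lower}, shows that testing requires almost as many vertices, even for a property of a very restricted form.

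\begin{thm}\label{thm:lower}
For every $K\ge C$ there is a graph partition property of order at most $K$ with the following features. It only requires that the parts have equal sizes and that certain pairs of parts span no edges. For every $\eps\le c/\log^2K$ and all sufficiently large $n$ divisible by the number of parts, each $\eps$-tester for it, adaptive or not, has sample complexity at least $cK/(\eps^2\log^3K)$.
\end{thm}

The exponents of $K$ and $1/\eps$ in the sample complexity are therefore $1$ and $2$, and they are attained simultaneously. For fixed large $K$, the two theorems give $\Theta(\eps^{-2})$ with no logarithmic factor.

\section{Application: Independent Sets}\label{sec:ind}
\subsection{Problem Formulation}
Let $\rho n$ be an integer, and let $\Pi_\rho$ be the property of having an independent set of size $\rho n$. If $e(U)$ counts the edges inside $U$, then
\[
\dist(G,\Pi_\rho)=\min_{|U|=\rho n}e(U)/n^r\le\rho^r/r!.
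\]
Estimating this distance is equivalent, by complementation, to estimating the density of the densest subhypergraph on $\rho n$ vertices. Theorem~\ref{thm:upper} applies, but it does not benefit from small $\rho$. We use Theorem~\ref{thm:main} with $K=1$ instead.

\subsection{Main Result and Discussion}
The following theorem is proved in Appendix~\ref{app:ind}.

\begin{thm}\label{thm:ind}
Let $0<\eps\le\rho^r/r!$ and $k_0=r\rho^{2r-1}/\big((r-1)!\,\eps\big)^2$. The property $\Pi_\rho$ has an $\eps$-estimator with sample complexity at most $Ck_0\log(3/\rho)\log^2k_0$. If $\rho\le1/2$, $\eps\le\rho^r/(8\,r!)$ and $n$ is sufficiently large, then every $\eps$-tester for $\Pi_\rho$ has sample complexity at least $ck_0/r$.
\end{thm}

For graphs, $k_0=2\rho^3/\eps^2$. Distance at most $\eps_1$ can therefore be distinguished from distance at least $\eps_2$ with $\widetilde O(\rho^3/(\eps_2-\eps_1)^2)$ samples, for all $0\le\eps_1<\eps_2\le\rho^2/2$. The result of \cite{Seth} requires $\eps_1\le\eps_2/\mathrm{polylog}(1/\eps_2)$, and \cite{BS,GNS} treat $\eps_1=0$. Those proofs use containers, which exploit the scarcity of edges inside the set. Our argument does not depend on how many edges the optimal set contains.

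\section{Conclusion}\label{sec:conc}
The partitions of a hypergraph and of a random sample can be compared with additive error only. This comparison determines, up to logarithmic factors, the sample complexity of testing and of distance estimation for partition properties and, at fixed uniformity, for independent sets. We have not closed the logarithmic gaps or the factor $r$ in Theorem~\ref{thm:ind}. We also do not claim that the number of queries in Theorem~\ref{thm:upper} is optimal (see \cite{He} for query lower bounds for Max-Cut), and our estimators search over all partitions of the sample.

\appendices

\section{Proof of Lemma~\ref{lem:dec}}\label{app:dec}
Let $\gamma$ denote the supremum in the lemma and fix $\nu^0\in\cN(\mu)$. By symmetry, it suffices to show that $\dist(P(\nu^0),\cQ(\mu'))\le r\gamma$.

Let $\bar\nu$ be a probability measure on $V\times[K]$ whose marginal $\omega$ is at most $(\mu+\mu')/\rho$. Let $\Lambda$ be the derivative of the polynomial map $P$ at $\bar\nu$. The dual unit ball of our norm consists of the pairs $\psi=(rc,\Theta)$ with $\|c\|_\infty\le1$ and $\|\Theta\|_\infty\le1$. Since $d$ is a symmetric tensor, we may replace $\Theta$ by its symmetrization. Then
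\[
\langle\psi,\Lambda\nu\rangle=r\sum_{x,a}h_a(x)\nu(x,a),\qquad
h_a(x)=c_a+\sum_{z\in V^{r-1},\,b\in[K]^{r-1}}\Theta_{a,b}\,A(x,z)\,\bar\nu^{\otimes(r-1)}(z,b).
\]
This has the form \eqref{eq:h}, with $\theta_a(z)$ the conditional mean of $\Theta_{a,b}$ given $z$. Hence $g=\max_ah_a$ belongs to $\cG(\mu+\mu')$. By \eqref{eq:S},
\[
\langle\psi,\Lambda\nu^0\rangle\le rS_\mu(g),\qquad
\max_{\nu\in\cN(\mu')}\langle\psi,\Lambda\nu\rangle=rS_{\mu'}(g).
\]
The set $\cN(\mu')$ is convex and compact, so the minimax theorem gives
\begin{equation}\label{eq:mm}
\min_{\nu\in\cN(\mu')}\|\Lambda(\nu^0-\nu)\|=\max_\psi\min_{\nu\in\cN(\mu')}\langle\psi,\Lambda(\nu^0-\nu)\rangle\le r\gamma .
\end{equation}

Fix an integer $T\ge1$ and put $\bar\nu_0=\nu^0$. For $0\le t<T$, let $\nu^{t+1}$ be a minimizer in \eqref{eq:mm} for $\bar\nu=\bar\nu_t$, and set $\bar\nu_{t+1}=\bar\nu_t+(\nu^{t+1}-\nu^0)/T$. Then
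\[
\bar\nu_t=\Big(1-\frac tT\Big)\nu^0+\frac1T\sum_{l=1}^t\nu^l .
\]
Each $\bar\nu_t$ is thus an admissible choice of $\bar\nu$, and $\bar\nu_T\in\cN(\mu')$. By Taylor's theorem, $\|P(\bar\nu_{t+1})-P(\bar\nu_t)\|\le r\gamma/T+O(T^{-2})$, with an implied constant independent of $t$ and $T$. Summing over $t$ and letting $T\to\infty$ proves the lemma.

\section{Proof of Lemma~\ref{lem:kh}}\label{app:kh}
We need two auxiliary lemmas. The first constructs approximations at all scales from a single information budget.

\begin{lem}\label{lem:sk}
Let $w$ be a random probability measure on a finite set. Suppose that it takes finitely many values and that $\KL(w\|\pi)\le\beta$ always, for a fixed $\pi$. Let $t_i=4^it_0$, where $t_0$ is a positive integer. Independently for each $i\ge1$, given $w$, let
\begin{itemize}
\item $Z_i$ consist of $t_i$ independent draws from $w$;
\item $w_i'$ be drawn from the conditional law of $w$ given $Z_i$;
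\item $Y_i$ consist of $t_i$ independent draws from $w_i'$.
\end{itemize}
Then $(w,Z_i)$, $(w_i',Z_i)$ and $(w_i',Y_i)$ have the same law, and $\sum_{i\ge1}\I(w;Y_i)/t_i\le2\beta$.
\end{lem}
\begin{IEEEproof}
The equality of laws follows from the construction. Moreover, $Z_i$ and $Y_i$ are conditionally independent given $w_i'$, so together they form $2t_i$ independent draws from $w_i'$.

Let $t\,a(t)$ be the mutual information between $w$ and $t$ independent draws from it. Then $0\le a(t)\le\E\,\KL(w\|\pi)\le\beta$. Expanding in entropies shows that two conditionally independent batches of $t$ draws have mutual information $2t\,a(t)-2t\,a(2t)$. In particular $a(2t)\le a(t)$. Since $w\to Z_i\to Y_i$ is a Markov chain,
\[
\frac{\I(w;Y_i)}{t_i}\le\frac{\I(Z_i;Y_i)}{t_i}=2\big(a(t_i)-a(2t_i)\big)\le2\big(a(t_i)-a(t_{i+1})\big).
\]
The sum of the right sides telescopes.
\end{IEEEproof}

\begin{lem}\label{lem:mi}
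If a function $\varphi:V\to\mathbb R$ is determined by a finitely valued random variable $Y$, then
\[
k\,\E(\mu_{-\xi}-\mu_\xi)(\varphi)\le2\Big(\I(\xi;Y)\;\E\sum_{j,\pm}\varphi(z_j^\pm)^2\Big)^{1/2}.
\]
\end{lem}
\begin{IEEEproof}
The left side is $\E\langle m,b\rangle$, where $m=\E[\xi\mid Y]$ and $b_j=\varphi(z_j^-)-\varphi(z_j^+)$. We use the entropy inequality
\begin{equation}\label{eq:DV}
q(f)\le\KL(q\|q_0)+\log q_0(e^f),
\end{equation}
with $q$ the law of $\xi$ given $Y$, with $q_0$ uniform, and with $f=\langle m,\cdot\rangle$. It gives $\|m\|_2^2\le\KL(q\|q_0)+\|m\|_2^2/2$. Hence $\E\|m\|_2^2\le2\I(\xi;Y)$, and Cauchy--Schwarz finishes the proof.
\end{IEEEproof}

\emph{Step 1: Representing the functions as means.}
Let $\mathcal Y=\{\pm1\}\times(V^{r-1}\cup\{*\})$. Define functions on $V$ and a probability measure on $\mathcal Y$ by
\[
F_{(e,*)}(x)=e,\quad F_{(e,z)}(x)=eA(x,z),\qquad
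\pi(e,*)=\tfrac14,\quad\pi(e,z)=\tfrac14(M/3)^{\otimes(r-1)}(z).
\]
If $h_a$ is as in \eqref{eq:h} and $|\lambda|\le2$, then $(h_a-\lambda)/6=\sum_yw_a(y)F_y$, where
\[
w_a(e,*)=\tfrac14\Big(1+\frac{e(c_a-\lambda)}3\Big),\qquad
w_a(e,z)=\tfrac14\Big(1+\frac{e\,\theta_a(z)}3\Big)\omega^{\otimes(r-1)}(z).
\]
This is a probability measure with $w_a\le2(3/\rho)^{r-1}\pi$. Therefore $\KL(w_a\|\pi)\le\kappa$.

For each $\xi$, fix a function $g$ attaining the supremum in Lemma~\ref{lem:kh}; one exists by compactness. Fix also an optimal quantile $\lambda$ for $S_{\mu_\xi}(g)$, and put $v=(g-\lambda)/6$. Then
\begin{equation}\label{eq:loc}
|v|\le1,\qquad \mu_\xi\{v>0\}\le\rho,\qquad S_{\mu_\xi}(g)=\lambda+\frac6\rho\mu_\xi(v_+).
\end{equation}
The product $w=w_1\otimes\dots\otimes w_K$ is a function of $\xi$, and $\KL(w\|\pi^{\otimes K})\le K\kappa$.

\emph{Step 2: Approximating at every scale.}
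Set $t_0=\lceil200\log k\rceil$ and $B=3t_0K\kappa$. We may assume $B\le\rho k$, since otherwise the first bound follows from $|S|\le2$. In particular $K\le k$ and $\rho k\ge1$. Put $\eta_i=2^{-i}$, and let $L$ be the least positive integer with $\eta_L^2\le B/(\rho k)$. Then
\begin{equation}\label{eq:L}
\tfrac12\sqrt{B/(\rho k)}\le\eta_L\le\sqrt{B/(\rho k)},\qquad L\le\log_2k .
\end{equation}

Apply Lemma~\ref{lem:sk} to $w$, using fresh randomness. For $1\le i\le L$ and $a\in[K]$, average $F_y$ over the $a$th coordinates $y$ of the draws in $Y_i$. Let $v_i$ be the pointwise maximum of these $K$ averages.

Fix $i$, $a$ and a point $x$. To compare the average from $Y_i$ with the mean under $w$, pass through the mean under $w_i'$ and the average from $Z_i$. By Lemma~\ref{lem:sk}, each of the three differences is distributed as the error of an empirical mean of $t_i$ conditionally independent variables in $[-1,1]$. By Hoeffding's inequality, each exceeds $\eta_i/3$ in absolute value with probability at most $2e^{-t_0/18}\le2k^{-11}$. Hence the event
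\[
\mathcal E=\big\{|v_i(z_j^\pm)-v(z_j^\pm)|\le\eta_i\text{ for all }i\le L,\ j\le k\text{ and both signs}\big\}
\]
fails with probability at most $12LKk^{-10}\le k^{-2}$.

Put $u_0=0$ and $u_i=(v_i-\eta_i)_+$. On $\mathcal E$, at all points $z_j^\pm$,
\begin{equation}\label{eq:sand}
(v-2\eta_i)_+\le u_i\le v_+\qquad(0\le i\le L).
\end{equation}
Let $D_i$ be $u_i-u_{i-1}$ clipped to $[-4\eta_i,4\eta_i]$. On $\mathcal E$, at the points $z_j^\pm$, the clipping has no effect, and $D_i\ne0$ implies $v>0$.

The function $D_i$ is determined by $(Y_i,Y_{i-1})$, where $Y_0$ is a constant. Put $J_i=\I(\xi;Y_i,Y_{i-1})$. Data processing and conditional independence given $w$ yield $J_i\le\I(w;Y_i)+\I(w;Y_{i-1})$. Lemma~\ref{lem:sk} then gives
\begin{equation}\label{eq:budget}
\sum_{i=1}^L\eta_i^2J_i\le\tfrac54\,t_0\cdot2K\kappa\le B .
\end{equation}

\emph{Step 3: The self-bounding inequality.}
Let $N_i$ be the expected number of the $2k$ points $z_j^\pm$, with multiplicity, at which $D_i\ne0$. By \eqref{eq:loc}, the points $z_j^{\xi_j}$ contribute at most $\rho k+1/k\le2\rho k$. Lemma~\ref{lem:mi}, applied to the indicator of $\{D_i\ne0\}$, shows that the other points contribute at most $2\sqrt{J_iN_i}$ more than these do. Thus
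\begin{equation}\label{eq:self}
N_i\le4\rho k+2\sqrt{J_iN_i},\qquad\text{and so}\qquad\sqrt{N_i}\le2\sqrt{J_i}+2\sqrt{\rho k}.
\end{equation}
We apply Lemma~\ref{lem:mi} again, now to $D_i$. With \eqref{eq:self}, \eqref{eq:budget} and Cauchy--Schwarz, it gives
\begin{equation}\label{eq:chain}
k\sum_{i=1}^L\E(\mu_{-\xi}-\mu_\xi)(D_i)\le\sum_{i=1}^L8\eta_i\sqrt{J_iN_i}\le\frac{16B}{\eta_L}+16\sqrt{\rho kLB}.
\end{equation}

\emph{Step 4: Conclusion.}
Bound $S_{\mu_{-\xi}}(g)$ by using the threshold $\lambda+12\eta_L$ in \eqref{eq:S}. On $\mathcal E$, by \eqref{eq:loc} and \eqref{eq:sand},
\[
S_{\mu_{-\xi}}(g)-S_{\mu_\xi}(g)\le12\eta_L+\frac6\rho\Big(\mu_{-\xi}\big((v-2\eta_L)_+\big)-\mu_\xi(v_+)\Big)
\le12\eta_L+\frac6\rho\sum_{i=1}^L(\mu_{-\xi}-\mu_\xi)(D_i).
\]
The first and last expressions are always at most $C/\rho$ in absolute value. The complement of $\mathcal E$ therefore adds at most $C/(\rho k^2)$ when we take expectations. By \eqref{eq:L} and \eqref{eq:chain}, the expected supremum is at most $C\sqrt{LB/(\rho k)}$. This is the first bound.

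For the second bound, note that $S_\mu(g)=\mu(g)$ when $\rho=1$. It suffices to bound $\E\sup_g\sum_j\xi_jg(z_j)$ by $CK\sqrt{\kappa k}$ for any fixed points $z_1,\dots,z_k$. Maurer's contraction inequality \cite{Mau} states that, for a $1$-Lipschitz function $\phi$ on Euclidean $\mathbb R^K$ and a bounded set of arrays $(y_{ja})$,
\[
\E\sup_y\sum_j\xi_j\phi(y_{j1},\dots,y_{jK})\le\sqrt2\,\E\sup_y\sum_{j,a}\xi_{ja}y_{ja},
\]
where the $\xi_{ja}$ are independent uniform signs. Take $\phi=\max$ and use Step~1 with $\lambda=0$. For each $a$ and each $t>0$, inequality \eqref{eq:DV} and Jensen's inequality give
\[
\E\sup_{\KL(w_a\|\pi)\le\kappa}\ \sum_yw_a(y)\sum_j\xi_{ja}F_y(z_j)\le\frac\kappa t+\frac{tk}2 .
\]
Choosing $t=\sqrt{2\kappa/k}$ and summing over $a$ completes the proof.

\section{Proof of Theorem~\ref{thm:upper}}\label{app:upper}
We first pass from fractional partitions to ordinary ones.

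\begin{lem}\label{lem:round}
Let $\rho=1$, let $\mu$ be uniform on $n$ points, and suppose that $A$ vanishes on tuples with a repeated entry. For every $\nu\in\cN(\mu)$ there is a partition $\sigma$ with $\|P(\nu_\sigma)-P(\nu)\|\le3r\sqrt{K/n}$.
\end{lem}
\begin{IEEEproof}
Write $P(\nu)=(s,d)$ and discard the labels with $s_a=0$. Independently give each $x$ the label $a$ with probability $n\nu(x,a)$. The resulting profile $(\hat s,\hat d)$ has mean $(s,d)$, and $\E\|\hat s-s\|_1\le\sum_a\sqrt{s_a/n}\le\sqrt{K/n}$.

For $b\in[K]^r$, put $p_b=\prod_is_{b_i}$ and $q_b=\sum_ir/(ns_{b_i})$. Only pairs of intersecting tuples contribute to the variance of $\hat d_b$. Classify such a pair by the nonempty set $R$ of positions in the second tuple whose vertices occur in the first. There are at most $r^{|R|}$ ways to match these positions, so
\[
\mathrm{Var}(\hat d_b)\le p_b^2\sum_{R\ne\emptyset}\prod_{i\in R}\frac r{ns_{b_i}}\le p_b^2(e^{q_b}-1).
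\]
Also $\E|\hat d_b-d_b|\le2d_b\le2p_b$. Using the first estimate when $q_b\le1$ and the second otherwise gives $\E|\hat d_b-d_b|\le2p_b\sqrt{q_b}$. Since $\sum_bp_b=1$ and $\sum_bp_bq_b\le r^2K/n$, we obtain $\E\|\hat d-d\|_1\le2r\sqrt{K/n}$.
\end{IEEEproof}

For a hypergraph $G'$ of any order, let $\Delta(G')$ be the least distance from the profile of an ordinary partition of $G'$ to $\cP_n$. We claim that
\begin{equation}\label{eq:edit}
\Delta(G)=r!\,\dist(G,\Pi).
\end{equation}
For a fixed partition, one edit changes $d$ by $r!/n^r$ in $\ell_1$. This proves the inequality $\le$. Conversely, let $\sigma$ have profile $(s,d)$ and let $(s',d')\in\cP_n$. Relabeling $n\|s-s'\|_1/2$ vertices gives a partition with sizes $s'$. This changes $\nu_\sigma$ by $\|s-s'\|_1$ in $\ell_1$, and hence changes $d$ by at most $r\|s-s'\|_1$. Since $d'$ is realizable with sizes $s'$, we can now insert or delete edges of each type to reach it. At most $\|(s,d)-(s',d')\|\,n^r/r!$ edits are needed, which proves \eqref{eq:edit}.

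If $n\le k$, put $\widehat G=G$. Otherwise draw $x_1,\dots,x_k$ uniformly and independently. Let $\widehat G$ be the hypergraph on $[k]$ in which $\{i_1,\dots,i_r\}$ is an edge when $A(x_{i_1},\dots,x_{i_r})=1$. Its set of fractional profiles is $\cQ(\mu_k)$. Lemma~\ref{lem:round}, applied to both hypergraphs, gives
\[
|\Delta(\widehat G)-\Delta(G)|\le d_{\mathrm H}\big(\cQ(\mu),\cQ(\mu_k)\big)+6r\sqrt{K/k}.
\]
Since $r^{3/2}/r!$ is bounded, Theorem~\ref{thm:main} and Markov's inequality show that this is at most $r!\,\eps/2$ with probability at least $0.9$.

Finally, query $Q$ independent uniform $r$-tuples of vertices of $\widehat G$, and use them to estimate $d$ for every partition of $\widehat G$. The sizes $s$ are known without queries. Apply Hoeffding's inequality and a union bound over at most $K^k$ partitions and $2^{K^r}$ sign tensors. For $Q=\lceil C(k\log K+K^r)/\eps^2\rceil$, all estimates have $\ell_1$ error at most $\eps\le r!\,\eps/2$ with probability at least $0.9$. Compute $\Delta(\widehat G)$ from these estimates and divide by $r!$. By \eqref{eq:edit}, the result is within $\eps$ of $\dist(G,\Pi)$ with probability at least $0.8$.

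\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}
We use moment matching, as in lower bounds for distribution estimation \cite{VV,WY}. After decreasing $K$ by a factor of at most $2$, we may assume that it is a large prime congruent to $1$ modulo $4$. Let $H$ be the Paley graph on $[K]$, identified with its adjacency matrix. It is regular, its nontrivial eigenvalues have absolute value at most $\sqrt K$, and the neighborhoods of any two vertices differ in at least $(K-1)/2$ elements.

The property $\Pi$ asks for parts $V_1,\dots,V_K$ of size $n/K$ with no edges between $V_a$ and $V_b$ whenever $H_{ab}=0$, including when $a=b$. Put $D=\lceil\log_2(100K)\rceil$ and $\tau=800\eps D^2$. By the assumption on $\eps$, we may take $\tau\le1/10$. We let $n\to\infty$ with $K$ and $\eps$ fixed, so rounding class sizes contributes only $o(1)$ below.

\emph{Step 1: Two distributions of inputs.}
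Let $t_i=(1-\cos(i\pi/D))/2$ for $0\le i\le D$, and let $t_*=-1/D^2$. Lagrange interpolation gives numbers $\ell_i$, of sign $(-1)^i$, such that $f(t_*)=\sum_i\ell_if(t_i)$ for every polynomial $f$ of degree at most $D$. Take $f=1$ and $f(t)=T_D(1-2t)$, where $T_D$ is the Chebyshev polynomial. This gives
\[
\sum_i\ell_i=1,\qquad\sum_i|\ell_i|=T_D(1+2/D^2)\le\cosh2<4 .
\]
Hence $Z=\sum_i(\ell_i)_+\le5/2$. The probability measures
\[
P_0=\frac1Z\sum_i(\ell_i)_+\delta_{t_i},\qquad
P_1=\frac1Z\Big(\delta_{t_*}+\sum_i(-\ell_i)_+\delta_{t_i}\Big)
\]
have the same first $D$ moments. The first is supported in $[0,1]$, and the second gives mass at least $2/5$ to $t_*$.

Draw $X_1,X_3,\dots,X_{K-2}$ independently from $P_0$, or independently from $P_1$. Set $X_{2l}=1-X_{2l-1}$, $X_K=1/2$, and $p_a=(1-\tau X_a)/K$. Then $\sum_ap_a=1-\tau/2$. Let $G$ have classes of sizes $p_an$, completely joined along the edges of $H$, together with $\tau n/2$ isolated vertices. Permute its vertices uniformly at random.

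\emph{Step 2: Distance to the property.}
Under $P_0$, every $p_a$ is at most $1/K$. Filling the classes with isolated vertices shows that $G\in\Pi$. Under $P_1$, with probability at least $0.99$, at least $K/10$ of the $X_a$ equal $t_*$. In that case
\begin{equation}\label{eq:excess}
\sum_a(p_a-1/K)_+\ge\tau/(10D^2).
\end{equation}

Assume \eqref{eq:excess}, and take any partition into equal parts $V_a$, with $\beta n^2$ forbidden edges. Let $W$ be the union of the $K$ classes of $G$, and put $s_a=|V_a\cap W|/n$. Let $G'$ be the graph on $W$ that completely joins the sets $V_a\cap W$ along the edges of $H$. The forbidden edges are exactly those of $G\setminus G'$.

The vectors $p$ and $s$ have the same sum, and each is within squared Euclidean distance $\tau/(2K)$ of $(1/K,\dots,1/K)$. For $s$, this follows from $0\le s_a\le1/K$ and $\sum_a(1/K-s_a)=\tau/2$. The eigenvalue bound gives $|p^{\mathsf T}Hp-s^{\mathsf T}Hs|\le\tau/\sqrt K$. The graphs $G$ and $G'$ have $p^{\mathsf T}Hp\,n^2/2$ and $s^{\mathsf T}Hs\,n^2/2$ edges, so
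\[
|G\triangle G'|/n^2\le2\beta+\tau/(2\sqrt K).
\]

Call a vertex \emph{bad} if its degree in $G\triangle G'$ is at least $n/8$. Consider two vertices in the same class of $G$ but in different parts $V_a$. Their neighborhoods agree in $G$. In $G'$ they differ in at least $\big(\frac{K-1}{2K}-\frac\tau2\big)n\ge n/4$ vertices. So one of the two is bad. Class $a$ therefore contains at least $(p_a-1/K)_+n$ bad vertices, and \eqref{eq:excess} gives $|G\triangle G'|/n^2\ge\tau/(160D^2)$. For large $K$ it follows that $\beta\ge\tau/(400D^2)=2\eps$. Thus $\dist(G,\Pi)\ge\eps$ for large $n$.

\emph{Step 3: Indistinguishability.}
Let $k=\lfloor KD/(60\tau^2)\rfloor$, and consider a tester that inspects at most $k$ vertices. Tell it the class of each vertex that it inspects, counting the isolated vertices as one more class. This determines the answers to all its queries. Because of the random permutation, the revealed classes form a sample without replacement, whatever the strategy. As $n\to\infty$ they become independent draws, conditionally on $p$. We may supply a Poisson number of draws with mean $2k$, since this is at least $k$ with probability at least $0.99$. The class counts then determine the law of everything the tester sees.

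Given $p$, these counts are independent Poisson variables. Those of class $K$ and of the isolated vertices have fixed laws. For the pair $(2l-1,2l)$, put $y=X_{2l-1}-1/2\in[-1,1]$. The two means are $2k(1-\tau/2\mp\tau y)/K$. Let $R_y$ be the likelihood ratio of this pair of counts with respect to $y=0$. The Poisson generating function gives
\[
\E_0[R_yR_{y'}]=e^{byy'},\qquad b=\frac{4k\tau^2}{K(1-\tau/2)}\le\frac D{4e},
\]
where $\E_0$ denotes expectation at $y=0$. Let $\bar R$ and $\bar R'$ be the averages of $R_y$ under $P_0$ and $P_1$, and let $m_i,m_i'$ be the corresponding moments of $y$. Since $m_i=m_i'$ for $i\le D$,
\[
\E_0(\bar R-\bar R')^2=\sum_{i>D}\frac{b^i}{i!}(m_i-m_i')^2\le4\sum_{i>D}4^{-i}=\tfrac43\,4^{-D}.
\]
The two laws of each pair of counts are thus within total variation distance $2^{-D}$. Different pairs are independent, so the full laws are within $K2^{-D}\le0.01$. With the two exceptional events above, this is incompatible with the gap of $1/3$ between the acceptance probabilities required of a tester. Since $k\ge cK/(\eps^2\log^3K)$, the theorem follows.

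\section{Proof of Theorem~\ref{thm:ind}}\label{app:ind}
Put $\alpha=r!\,\eps/\rho^r\le1$, so that $k_0=r^3/(\rho\alpha^2)$. Let $k=\lceil Ck_0\log(3/\rho)\log^2k_0\rceil$. If $n\le k$, read all of $G$. Otherwise take $K=1$, let $\mu$ be uniform, and let $d_{\min}(\mu)$ be the least value of $d$ in $\cQ(\mu)$. We claim that
\begin{equation}\label{eq:ind}
d_{\min}(\mu)\le\frac{r!}{\rho^r}\dist(G,\Pi_\rho)\le d_{\min}(\mu)+\frac r{\sqrt{\rho n}} .
\end{equation}
The left inequality holds because the uniform measure on any $\rho n$ vertices lies in $\cN(\mu)$. For the right one, take a minimizer $\nu$ and put each $x$ into a set $U$ independently with probability $\rho n\,\nu(x)$. Then $\E\,e(U)=d_{\min}(\mu)(\rho n)^r/r!$ and $\E(\rho n-|U|)_+\le\sqrt{\rho n}$. Delete or add vertices until $|U|=\rho n$. Deletions create no edges, and each addition creates at most $(\rho n)^{r-1}/(r-1)!$. This proves \eqref{eq:ind}.

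By Theorem~\ref{thm:main} and Markov's inequality, $|d_{\min}(\mu_k)-d_{\min}(\mu)|\le\alpha/2$ with probability at least $2/3$. Since $n>k$, we also have $r/\sqrt{\rho n}\le\alpha/2$. Hence $\rho^rd_{\min}(\mu_k)/r!$ is an $\eps$-estimate of $\dist(G,\Pi_\rho)$.

The lower bound extends the example of \cite{FLS}. Let $\delta=4\alpha/r\le1/(2r)$. Choose a uniformly random set $U_0$ of size either $\rho n$ or $\lfloor(1-\delta)\rho n\rfloor$, and let the edges be all $r$-sets not contained in $U_0$. The first hypergraph has $\Pi_\rho$. The second has distance
\[
\frac{\rho^r}{r!}\big(1-(1-\delta)^r\big)-o(1)\ge\frac{\rho^r}{r!}\cdot\frac{r\delta}2-o(1)=2\eps-o(1).
\]
As in Appendix~\ref{app:lower}, a tester that inspects $k$ vertices must, in the limit $n\to\infty$, distinguish $k$ independent Bernoulli variables of mean $\rho$ from $k$ of mean $(1-\delta)\rho$. For $\rho\le1/2$, the relative entropy of the latter law with respect to the former is at most $2k\delta^2\rho$. Pinsker's inequality then requires $k\ge c/(\rho\delta^2)=ck_0/(16r)$, which completes the proof.

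\end{document}
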